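\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exa}[equation]{Example}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Nm}{N}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\Af{{\mathbb A}_{\mathrm{fin}}}
\def\HH{{\mathbb H}}
\def\p{{\mathfrak p}}
\def\so{{\mathfrak{so}}}
\def\cN{{\mathcal N}}

\begin{document}

\title[Counting Totally Geodesic Submanifolds]
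{Counting Totally Geodesic Submanifolds in Arithmetic Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{\it Abstract}

In a congruence arithmetic hyperbolic $n$-orbifold of simplest type, the number
of totally geodesic suborbifolds of dimension $k$ and volume at most $T$ is
asymptotic to $c\,T^{(n+1-k)/k}$ for every $2\le k\le n-1$. The constant $c>0$
is a finite linear combination of products of local densities. The same order
of magnitude holds without the congruence hypothesis. As an application, the
number of totally geodesic hypersurfaces of volume at most $T$ in any hyperbolic
orbifold of finite volume and dimension $n\ge3$ is either bounded or of order
$T^{2/(n-1)}$. For $n=3$ we obtain the linear bound expected by Mohammadi and
Oh, and the asymptotic formula suggested by Sarnak for all Bianchi groups.

\bigskip

{\it MSC classification} : 11E12, 11F06, 11G50, 22E40, 57K32

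\bigskip

{\it Keywords} : totally geodesic submanifold, arithmetic lattice, mass formula.

\section{Introduction}

The prime geodesic theorem counts the closed geodesics of a hyperbolic manifold
by length. Its analogue in higher dimension asks for the number of totally
geodesic submanifolds of dimension $k\ge2$ and volume at most $T$. A
non-arithmetic manifold has only finitely many maximal ones (see \cite{BFMS} and
\cite{MM}), so this is a question about arithmetic manifolds. It has mainly been
studied for surfaces in $3$-manifolds. Sarnak \cite{Sa} suggested that the count
is asymptotic to $cT$ for Bianchi orbifolds. Jung \cite{Ju} proved this under
restrictions on the imaginary quadratic field, by computing the areas of an
explicit list of the surfaces. For an arithmetic $3$-manifold which contains one
such surface, Linowitz, McReynolds, Pollack and Thompson \cite{LMPT} obtained a
lower bound of order $T/\sqrt{\log T}$. Mohammadi and Oh \cite{MO} proved the
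upper bound $O(T^{5+\epsilon})$ for all hyperbolic $3$-manifolds of finite
volume, and pointed out that heuristics suggest $O(T)$. In higher dimension
there are polynomial isolation estimates for closed orbits (see \cite{EMV}), but
we know of no earlier determination of the rate of growth. Here we determine it
for lattices of simplest type, in every dimension and codimension.

Let $F\subset\R$ be a totally real number field of degree $f$, with ring of
integers $o$ and ring of finite adeles $\Af$. The letter $\p$ denotes a finite
prime of $F$, and $q=\Nm\p$ is its norm. Let $V$ be a quadratic space over $F$
of dimension $n+1\ge4$, with bilinear form $(\ ,\ )$. We assume that
$V_\R=V\otimes_F\R$ has signature $(n,1)$ and that $V$ is positive definite at
the other real places. The negative lines in $V_\R$ form the hyperbolic space
$\HH^n$, on which $G(F)$ acts for $G=\Spin(V)$.

A lattice $\Gamma$ of isometries of $\HH^n$ is \emph{arithmetic of simplest
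type} if, for some such $V$, it is commensurable with the image of
$G(F)\cap K_0$, where $K_0$ is a compact open subgroup of $G(\Af)$. It is a
\emph{congruence} lattice if it contains such an image. All arithmetic lattices
in even dimension and all non-uniform arithmetic lattices are of simplest type.
We write $M=\Gamma\backslash\HH^n$, fix $2\le k\le n-1$, and set
$$N=n+1,\qquad m=n-k,\qquad r=\frac{k(k+1)}2,\qquad \alpha=\frac{n+1-k}{k}.$$

\begin{definition}
A \emph{plane} is a complete totally geodesic subspace $\Pi\subset\HH^n$ of
dimension $k$. It is \emph{closed} if its quotient
$\Sigma=\Gamma_\Pi\backslash\Pi$ by its stabilizer in $\Gamma$ has finite
volume. We denote by $\cN_k(M,T)$ the number of $\Gamma$-orbits of closed planes
with $\vol(\Sigma)\le T$.
\end{definition}

Thus $\cN_k(M,T)$ counts the immersed totally geodesic suborbifolds of $M$, and
their finite covers are not counted again. Our main theorem is the following.

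\begin{thm}\label{main}
If $\Gamma$ is a congruence arithmetic lattice of simplest type and
$2\le k\le n-1$, then there is $c>0$ such that
$$\cN_k(M,T)\sim c\,T^{(n+1-k)/k}$$
as $T\to\infty$.
\end{thm}

The constant is given in (\ref{constant}), and Corollary \ref{euler} writes it
as a finite linear combination of Euler products. The order of magnitude does
not depend on the congruence hypothesis, and for hypersurfaces it can be found
for every lattice.

\begin{thm}\label{order}
Let $M=\Gamma\backslash\HH^n$ have finite volume, with $n\ge3$.

1). If $\Gamma$ is arithmetic of simplest type and $2\le k\le n-1$, then
$\cN_k(M,T)\asymp T^{(n+1-k)/k}$ for large $T$.

2). For arbitrary $\Gamma$, either $\cN_{n-1}(M,T)$ is bounded, or
$\cN_{n-1}(M,T)\asymp T^{2/(n-1)}$ for large $T$.
\end{thm}

We do not prove that $T^{-\alpha}\cN_k(M,T)$ has a limit for non-congruence
lattices, and we do not treat $k\le n-2$ for the other types of arithmetic
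lattices.

The proof replaces $\Gamma$-orbits by adelic orbits weighted by Tamagawa
volumes, as is done for integral points in \cite{BR} and \cite{WX}. For a plane
defined over $F$, the volume of $\Sigma$ is then a power of a height, divided by
a product of local densities and by the order of a finite group which is
determined locally. The main term comes from the distribution of these factors
over the rational points of a Grassmannian. When $n\ge2k+1$ there can also be
closed planes defined over larger fields, as was discovered by Belolipetsky,
Bogachev, Kolpakov and Slavich \cite{BBKS}. They have to be bounded uniformly in
the field.

Closed planes and their stabilizers are described in Section \ref{sec.planes}.
In Section \ref{sec.vol} we compute the volumes for the planes defined over $F$,
and in Section \ref{sec.mass} we show by the mass formula that the other planes
are negligible. Theorem \ref{main} is proved in Section \ref{sec.count}. In
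Section \ref{sec.app} we deduce Theorem \ref{order} and work out the case of
$3$-orbifolds.

\section{Closed planes}\label{sec.planes}

Until Section \ref{sec.app}, the lattice $\Gamma$ is of simplest type. Fix an
$o$-lattice $L\subset V$ with $(L,L)\subset o$. Fix also a finite set $S$ of
primes which contains the dyadic primes and those at which $L$ is not
unimodular. We will enlarge $S$ a finite number of times. Implied constants may
depend on $\Gamma,V,L,S,\epsilon$ and on fixed test functions, but not on the
plane or the prime under consideration.

If $\Gamma'$ has index $I$ in $\Gamma$, then each $\Sigma$ has at most $I$
preimages $\Sigma'$ in $\Gamma'\backslash\HH^n$, and
\begin{equation}\label{comm}
\vol(\Sigma)\le\vol(\Sigma')\le I\cdot\vol(\Sigma).
\end{equation}

The following lemma is a case of the classification in \cite{BBKS}. We include
a short proof.

\begin{lem}\label{structure}
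Let $\Pi$ be a closed plane and let $W_\R\subset V_\R$ be its span. There are a
totally real number field $E$ with $F\subset E\subset\R$ and a subspace
$W\subset V\otimes_FE$ with $W\otimes_E\R=W_\R$, such that the $d=[E:F]$
conjugates of $W$ over $F$ are pairwise orthogonal. The space $W$ is positive
definite at all real places of $E$ except the given one.
\end{lem}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the stabilizer of
$\Pi$ in $\OO(L)$. It is defined over $F$, and
$\mathfrak g_\R\subset\so(W_\R)\oplus\so(W_\R^\perp)$. By Borel's density
theorem it maps onto the first summand, which is simple and non-compact. It
therefore cannot embed in the second summand, which is compact. So it contains a
non-zero ideal of $\so(W_\R)$, and hence all of $\so(W_\R)$.

Let $\mathfrak s$ be any simple ideal of $\so(W_\C)$. It is an ideal of
$\mathfrak g_\C$ and $\mathfrak sV_\C=W_\C$. For $\sigma\in\mathrm{Aut}(\C/F)$,
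the simple ideal $\mathfrak s^\sigma$ either lies in $\so(W_\C)$ or commutes
with it. In the first case $W_\C^\sigma=W_\C$. In the second case
$\mathfrak s^\sigma\subset\so(W_\C^\perp)$, so $W_\C^\sigma\perp W_\C$. Thus the
distinct conjugates are orthogonal and finite in number, and $W_\C$ has a field
of definition $E\subset\R$ which is finite over $F$.

Let $\sigma:E\to\C$ be different from the inclusion. Then $W^\sigma$ lies in the
complexification of a positive definite space, namely $W_\R^\perp$ or a
conjugate of $V$. So it is not orthogonal to its complex conjugate. It follows
that $\sigma$ is real and $W^\sigma$ is positive definite.
\end{proof}

We call $\Pi$ and $\Sigma$ \emph{rational} if $E=F$, and \emph{irrational}
otherwise. The rational ones are the subform subspaces of \cite{BBKS}.

The next lemma controls the cusps uniformly in $\Sigma$.

\begin{lem}\label{cusp}
For every $\epsilon>0$ there is a compact subset of $M$ whose preimage in each
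$\Sigma$ has volume at least $(1-\epsilon)\vol(\Sigma)$.
\end{lem}

\begin{proof}
Choose a $\Gamma$-invariant family of disjoint horoballs whose complement is
compact modulo $\Gamma$. Write one of them as $\{y>1\}$ in the upper half space,
and let $t>0$. We map $\Pi\cap\{y>e^t\}$ into $\Pi\cap\{y>1\}$ as follows. If
$\Pi$ is vertical, move each point down by the distance $t$. This multiplies
volumes by $e^{(k-1)t}$. If $\Pi$ is a hemisphere, then $y=R/\cosh s$ on $\Pi$,
where $s$ is the distance from the top, and we replace $s>0$ by $s+t$. This
multiplies volumes by $(\sinh(s+t)/\sinh s)^{k-1}\ge e^{(k-1)t}$. These maps are
injective and compatible with $\Gamma_\Pi$. So the part of $\Sigma$ at depth
more than $t$ in the horoballs has volume at most $e^{-(k-1)t}\vol(\Sigma)$.
\end{proof}

For the rest of this section, $\Gamma$ is a congruence lattice. It has a normal
subgroup of finite index whose preimage in $\OO(V_\R)$ is contained in
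$\End_F(V)$ and spans it. By the Skolem--Noether theorem, every element of
$\Gamma$ is therefore represented by a similitude of $V$ defined over $F$.

Let $\Lambda$ be the preimage of $\Gamma$ in $G(F)$, and let $K$ be its closure
in $G(\Af)$. By strong approximation (Theorem 7.12 in \cite{PR}) and the
congruence hypothesis, $K$ is compact and open and $\Lambda=G(F)\cap K$. Let
$\widetilde\Gamma$ be the preimage of $\Gamma$ in $\OO(V)(F)$. It normalizes
$\Lambda$ and $K$, and we obtain the finite group
$$\Theta=\widetilde\Gamma/(\text{image of }\Lambda).$$
We choose $L$ to be stable under $K$. We take $S$ so large that
$K=K_S\times\prod_{\p\notin S}K_\p$ with $K_\p=\Spin(L_\p)$, and that
$\widetilde\Gamma$ preserves $L_\p$ for $\p\notin S$.

Let $Y$ be the Grassmannian of $m$-dimensional subspaces of $V$. Let
$Y^+\subset Y(F\otimes_\Q\R)$ be the open set of subspaces which are positive
definite at all real places. The rational planes correspond to the points
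$U\in Y(F)\cap Y^+$ by $W=U^\perp$, and we write $\Pi_U$ and $\Sigma_U$. All
these planes are closed, by the theorem of Borel and Harish-Chandra.

\begin{definition}
Let $U=(U_\p)\in Y(\Af)$ have non-degenerate components. We define $\Theta(U)$
to be the subgroup of those $g\in\Theta$ for which there is $\kappa\in K$ such
that $g\kappa$ is the identity on every $U_\p$.
\end{definition}

The condition is local, so that
$\Theta(U)=\Theta_S(U)\cap\bigcap_{\p\notin S}\Theta_\p(U)$ with the evident
notation. Each of these subgroups depends only on the $K$-orbit of $U$. The
following proof is the strong approximation argument for representations by
indefinite forms (see \cite{Kn}).

\begin{lem}\label{theta}
Let $U\in Y(F)\cap Y^+$, $W=U^\perp$ and $\Lambda_W=\Lambda\cap\Spin(W)$. Then
the image of $\Lambda_W$ has index $\sharp\Theta(U)$ in
$\widetilde\Gamma\cap\OO(W)$.
\end{lem}

\begin{proof}
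The pointwise stabilizer of $U$ in $G$ is $\Spin(W)$. So the index is the number
of classes in $\Theta$ which meet $\OO(W)$, and these classes lie in
$\Theta(U)$.

Conversely, suppose that $g\kappa$ is the identity on $U\otimes\Af$. Since
$\dim W\ge3$, every element of $F^\times$ which is positive at the definite
places is a spinor norm from $\SO(W)(F)$, by 101:8 in \cite{OM}. We can
therefore multiply $g^{-1}$ on the right by an element of $\OO(W)(F)$ to make
its determinant and spinor norm trivial. This gives $\sigma\in G(F)$ which
agrees with $g^{-1}$ on $U$. Then $\kappa^{-1}\sigma\in\Spin(W)(\Af)$. The group
$\Spin(W)$ is almost $F$-simple and non-compact at infinity, so strong
approximation gives $\kappa^{-1}\sigma=\kappa'h$ with $\kappa'\in K$ and
$h\in\Spin(W)(F)$. Now $\sigma h^{-1}\in G(F)\cap K=\Lambda$, and
$g\sigma h^{-1}$ is the identity on $U$.
\end{proof}

\section{Volumes of rational planes}\label{sec.vol}

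On a quadratic space $Z$ over a local field we use the Haar measure $\mu$ for
which the lattice, or parallelepiped, spanned by a basis has measure
$|\det(\text{Gram matrix})|^{1/2}$. Over a finite product of local fields we use
the product measure. This applies to the quadratic space $\so(Z)=\wedge^2Z$, and
so gives Haar measures $\mu$ on $\OO(Z)$ and $\Spin(Z)$. Let $Z$ have dimension
$k+1$ over a totally real field $E$ of discriminant $D$. By the product formula
and the values of the Tamagawa numbers (see \cite{We}), the product of the local
measures satisfies
\begin{equation}\label{tam}
\begin{aligned}
\mu\big(\Spin(Z)(E)\backslash\Spin(Z)(\A_E)\big)&=D^{r/2},\\
\mu\big(\SO(Z)(E)\backslash\SO(Z)(\A_E)\big)&=2D^{r/2}.
\end{aligned}
\end{equation}

\begin{lem}\label{lie}
Let $Z$ be a quadratic space of dimension at most $N$ over $F_\p$. Let
$\mathcal B$ be a subalgebra of $\End(Z)$, possibly without the identity, which
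is stable under the adjoint $*$. Let $\mathcal H=\OO(Z)\cap(1+\mathcal B)$, with
Lie algebra $\mathfrak h$. For matching Haar measures and every lattice
$P\subset Z$,
$$\mu\{g\in\mathcal H: gP=P\}\asymp\mu\{\xi\in\mathfrak h:\xi P\subset P\}.$$
The implied constants depend only on $F$ and $N$.
\end{lem}

\begin{proof}
Let $R=\{X\in\mathcal B: XP\subset P,\ X^*P\subset P\}$, and let $R^+$ and $R^-$
be its symmetric and skew parts. The two sets in the statement are
$$\mathcal U(R)=\{1+X: X\in R,\ X+X^*+X^*X=0\}$$
and $R^-$. Let $\p$ be odd. The derivative of the equation at $g=1+X$ is
$X'\mapsto g^*X'+X'^*g$, which maps $R$ onto $R^+$. Thus $\mathcal U$ is smooth,
and
\begin{equation}\label{smooth}
\mu(\mathcal U(R))=q^{-\dim\mathfrak h}\cdot\sharp\,\mathcal U(R/\p R)\cdot\mu(R^-).
\end{equation}
The special fibre is a linear algebraic group defined by a bounded number of
quadratic equations. So it has a bounded number of components, and
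$\asymp q^{\dim\mathfrak h}$ points. For the finitely many dyadic $\p$, the
exponential is a measure preserving bijection from $4\p R^-$ to
$\mathcal U(4\p R)$, and these have bounded index in $R^-$ and $\mathcal U(R)$.
\end{proof}

Let $\Gamma$ again be a congruence lattice. For a non-degenerate
$U\in Y(F_\p)$, put $W=U^\perp$ and $H_\p(U)=|\det(L_\p\cap U)|_\p^{-1/2}$.
Define the local densities
$$\beta_\p(U)=H_\p(U)^k\,\mu(K_\p\cap\Spin(W))\quad(\p\notin S),$$
$$\beta_S(U)=\prod_{\p\in S}H_\p(U)^k\cdot\mu(K_S\cap\Spin(W)).$$
For $\p\notin S$, let $\overline U$ and $\overline W$ be the images of
$L_\p\cap U$ and $L_\p\cap W$ in $\overline L=L/\p L$. They are orthogonal
complements of each other. Let $\rho_\p(U)$ be the dimension of their common
radical, and let $\overline W_0$ be the quotient of $\overline W$ by this
radical.

\begin{lem}\label{beta}
One has $\beta_S\asymp1$ and $\beta_\p\asymp1$. If $\p\notin S$ and
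$\rho_\p(U)\le1$, then $\Theta_\p(U)=\Theta$ and
$$\beta_\p(U)=q^{-\dim\Spin(\overline W_0)}\cdot\sharp\Spin(\overline W_0)(\mathbb F_q).$$
This is $1+O(q^{-2})$ if $\rho_\p(U)=0$, and $1+O(q^{-1})$ if $\rho_\p(U)=1$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lie} with $\mathcal B=\End(W)$ and $P=L_\p$, and write
$L_W=L_\p\cap W$. For $\p\notin S$ one has $R=L_W\otimes L_W$ and
$$\mu(R^-)=\mu(\wedge^2L_W)=|\det L_W|_\p^{k/2}=H_\p(U)^{-k}.$$
For $\p\in S$ these equalities hold up to bounded factors. The images of $K_\p$
and $K_S$ have bounded index in the orthogonal groups of the local lattices, so
the first assertion follows.

For $\p\notin S$, the group $\mathcal U(R/\p R)$ is the pointwise stabilizer of
$\overline U$ in $\OO(\overline L)$. It is the semidirect product of
$\OO(\overline W_0)$ and a connected unipotent group. Since
$\Spin(L_\p)\to\SO(L_\p)$ is \'etale, (\ref{smooth}) holds for the preimage in
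the spin group as well. This gives the formula for $\beta_\p$. The group
$\Spin(\overline W_0)$ is connected if $\rho_\p\le1$ and semi-simple if
$\rho_\p=0$, which gives the two estimates.

Finally, if $\rho_\p\le1$ then $L_W$ has a unimodular summand of rank $2$. Its
orthogonal group realizes both determinants and both unit spinor norms in all
combinations. So it maps onto the quotient of $\OO(L_\p)$ by the image of
$K_\p$, and $\Theta_\p(U)=\Theta$.
\end{proof}

\begin{definition}
A point $U\in Y(F)\cap Y^+$ is \emph{special} if some element of
$\Gamma_{\Pi_U}$ does not act on $U$ as a scalar, or if some non-trivial element
of $\Gamma$ fixes $\Pi_U$ pointwise.
\end{definition}

\begin{prop}\label{volume}
There is a constant $C_0>0$, depending only on $F$ and $k$, with the following
property. Put
$$H(U)=\prod_\p H_\p(U)\quad\text{and}\quad
\Phi(U)=C_0\cdot\sharp\Theta(U)\cdot\beta_S(U)\prod_{\p\notin S}\beta_\p(U).$$
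Then $\vol(\Sigma_U)\asymp H(U)^k/\Phi(U)$ for all $U\in Y(F)\cap Y^+$, and
equality holds if $U$ is not special. The pointwise stabilizer of $\Pi_U$ in
$\Gamma$ has bounded order.
\end{prop}

\begin{proof}
By strong approximation and (\ref{tam}), the covolume of $\Lambda_W$ in
$\Spin(W)(F\otimes_\Q\R)$ is a constant divided by $\mu(K\cap\Spin(W)(\Af))$.
The kernel of the action of $\Lambda_W$ on $\Pi_U$ is $\{\pm1\}$, and the real
forms of $W$ do not depend on $U$. Hence
$$\vol(\Lambda_W\backslash\Pi_U)=\sharp\Theta(U)\cdot H(U)^k/\Phi(U)$$
for a suitable $C_0$.

The stabilizer of $U$ in $\Lambda$ acts on the totally definite lattice
$L\cap U$ through a finite subgroup of $GL_{mf}(\Z)$, and the kernel is
$\Lambda_W$. So the image of $\Lambda_W$ has bounded index in $\Gamma_{\Pi_U}$.
This gives the order of magnitude and the last assertion.

If $U$ is not special, every element of $\Gamma_{\Pi_U}$ is represented by a
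unique similitude over $F$ which is the identity on $U$, and this is an
isometry. Thus $\Gamma_{\Pi_U}=\widetilde\Gamma\cap\OO(W)$. This group acts
faithfully on $\Pi_U$, and Lemma \ref{theta} gives the equality.
\end{proof}

\section{Mass estimates for irrational planes}\label{sec.mass}

In this section we show that the irrational planes contribute a smaller power of
$T$. By (\ref{comm}), we may take $\Gamma$ to be the image of $\OO(L)$.

Let $\Pi$ be irrational, with $E$, $W$ and $d\ge2$ as in Lemma \ref{structure}.
Since the conjugates of $W$ are orthogonal, the trace $V\otimes_FE\to V$
identifies $W$, with the form $\Tr_{E/F}(\ ,\ )$, with an $F$-subspace of $V$.
We write
$$V=W\perp U,\qquad N'=d(k+1),\qquad u=\dim U=N-N'.$$
An isometry of $V$ preserves $\Pi$ exactly when it preserves $W$ and is
$E$-linear there. So the $\Gamma$-orbit of $\Pi$ is determined by $E\subset\R$
and the isomorphism class of the triple $(W,U,L)$, in which $L$ is viewed as a
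lattice in $W\perp U$. Orthogonal groups and exterior squares of $W$ are taken
over $E$. Dual lattices $X^\vee$ are taken for the $F$-bilinear forms.

Let $P=P_0\perp P_1$ be the largest $(o_E\times o)$-submodule of $L$. Thus $P_0$
is the largest $o_E$-submodule of $L_0=L\cap W$, and $P_1=L\cap U$. For each
$\p$ put
$$j_\p=[L_\p:P_\p],\qquad v_\p=\mu(\OO(W_\p)\cap\OO(L_\p))^{-1},$$
$$a_\p=\mu(\OO(P_{0,\p}))^{-1},\qquad b_\p=\mu(\OO(P_{1,\p}))^{-1}.$$
Let $\ell_\p$ be the number of lattices in $W_\p\perp U_\p$ which are isometric
to $L_\p$ and whose largest $(o_E\times o)$-submodule is $P_\p$. The numbers
$j_\p,a_\p,b_\p,\ell_\p$ depend only on the isometry class of $P_\p$. The next
four lemmas are local, and we drop the subscript $\p$ in them.

\begin{lem}\label{lower}
One has $v\gg\max(a,j^{k/2})$.
\end{lem}

\begin{proof}
The stabilizer of $L$ in $\OO(W)$ preserves $P_0$, so $v\ge a$.

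Let $J=[L_0:P_0]$. By duality $P_0^\vee=o_EL_0^\vee$ and
$[P_0^\vee:L_0^\vee]=J$. Let $X\subset\wedge^2W$ be the $o$-span of the elements
$x\wedge y$ with $x,y\in L_0^\vee$. We claim that
\begin{equation}\label{wedge}
[\wedge^2P_0^\vee:X]\le J^{k/2}.
\end{equation}
This may be checked after an unramified extension of $F_\p$. Once the residue
field is large enough, a general $(k+1)$-tuple $x_0,\dots,x_k$ in $L_0^\vee$ is
an $o_E$-basis of $P_0^\vee$. Let $I_t\subset o_E$ be the group of
$x_t$-coordinates of the elements of $L_0^\vee\cap(Ex_0+\dots+Ex_t)$. Then
$J=\prod_t[o_E:I_t]$. Order the vectors $x_s\wedge x_t$ with $s<t$ first by $t$
and then by $s$. The graded piece of $X$ at $x_s\wedge x_t$ contains both $I_s$
and $I_t$. Its index in $o_E$ is therefore at most
$([o_E:I_s][o_E:I_t])^{1/2}$, and the product over $s<t$ gives (\ref{wedge}).

Let $\Delta$ be the index of $o_E$ in the inverse different. The measures of a
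lattice and its dual, in a space of dimension $t$ over $E$, have product
$\Delta^t$. Hence
$$\mu(\wedge^2P_0^\vee)=\mu(P_0^\vee)^k=\Delta^r[P_0^\vee:P_0]^{k/2}.$$
By (\ref{wedge}),
$$\mu(X^\vee)=\Delta^r/\mu(X)\le\big(J/[P_0^\vee:P_0]\big)^{k/2}
=\big(J\,[L_0^\vee:L_0]\big)^{-k/2}.$$
The projection $L'$ of $L$ to $W$ has bounded index in $L_0^\vee$, and
$j=J[L':L_0]$. Thus $\mu(X^\vee)\ll j^{-k/2}$. If $\xi\in\so(W)$ satisfies
$\xi L\subset L$, then $\Tr(\xi,x\wedge y)\in o$ for all $x,y\in L'$. So the
lattice of these $\xi$ is contained in $X^\vee$ up to bounded index, and the
result follows from Lemma \ref{lie}.
\end{proof}

We write $\len$ for the length of a finite $o$-module.

\begin{lem}\label{over}
Let $q$ be odd and large in terms of $N$. Let $P$ be an integral quadratic
lattice of rank $N$ over the local ring $o$, and let $A=P^\vee/P$. The number of
unimodular lattices containing $P$ is at most $q^{(\len\End(A)-\len A)/8}$.
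\end{lem}

\begin{proof}
Put $\rho_t=\dim\p^{t-1}A/\p^tA$ and $\phi(x)=x(x-1)/8$. The exponent in the
statement is $\sum_{t\ge1}\phi(\rho_t)$. We use induction on the largest $e$
with $\rho=\rho_e\ne0$. The case $A=0$ is trivial. If $e=1$, we are counting
Lagrangian subspaces of $A$. They exist only for even $\rho$, and their number
is $O(q^{\rho(\rho-2)/8})=O(q^{\phi(\rho)-1/4})$.

Let $e\ge2$, let $\pi$ be a uniformizer, and let $P_{(e)}$ be the Jordan
component of $P$ of scale $\p^e$. A unimodular lattice containing $P$ lies in
$P^\vee$. Its image $I$ in $\pi^{-e}P_{(e)}/\pi^{1-e}P_{(e)}$ is totally
isotropic for the non-degenerate form $\pi^e(\ ,\ )$ modulo $\p$. Let
$s=\dim I$ and $w=\rho-2s$. For given $s$ there are
$O(q^{s(\rho-s)-s(s+1)/2})$ choices of $I$.

The unimodular lattice contains the dual $P'$ of the preimage of $I$ in
$P^\vee$. Lift a hyperbolic basis adapted to $I$. One sees that $P'$ is obtained
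from $P$ by replacing $P_{(e)}$ by a component of scale $\p^{e-1}$ and rank $2s$
and a component of scale $\p^{e-2}$ and rank $w$. So $P'$ is integral, $\rho_e$
becomes $0$, $\rho_{e-1}$ decreases by $w$, and the other $\rho_t$ do not
change. Since $\rho_{e-1}\ge\rho$,
$$s(\rho-s)-\frac{s(s+1)}2+\phi(\rho_{e-1}-w)-\phi(\rho_{e-1})-\phi(\rho)
\le-\frac{s+w(w-1)}4 .$$
If $\rho\ge2$, the right side is at most $-1/4$. For large $q$ this absorbs the
implied constant and the sum over $s$. If $\rho=1$, then $I=0$ is the only
choice and the right side is $0$. In both cases the bound for $P'$ gives the
bound for $P$.
\end{proof}

We enlarge $S$ so that Lemma \ref{over} applies at all $\p\notin S$.

\begin{lem}\label{large}
If $\p\notin S$, then $a^{1/2}b\ell\ll j^{N'/4+u/2-1/4}$.
\end{lem}

\begin{proof}
Let $A_0=P_0^\vee/P_0$ and $A_1=P_1^\vee/P_1$. Put $y=\len A_1$ and
$i=\len(L_0/P_0)$. Since $L$ is unimodular, $L_0^\vee/L_0\cong A_1$. Hence
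$\len A_0=y+2i$ and $j=q^{y+i}$. Put
$$Q_0=\len\End_o(A_0),\qquad Q_E=\len\End_{o_E}(A_0),\qquad Q_1=\len\End_o(A_1).$$

Suppose that a lattice has an orthogonal basis whose norms have valuations
$c_t$. Its stabilizer in the Lie algebra then has measure
$q^{-\sum_{s<t}|c_s-c_t|/2}$. This does not change when a constant is added to
all $c_t$, and $|c_s-c_t|=c_s+c_t-2\min(c_s,c_t)$. Apply this to $P_1$, and to
$P_0$ at each prime of $E$, where we add the valuation of the different. Lemma
\ref{lie} gives
\begin{equation}\label{ab}
a\asymp q^{((k+1)(y+2i)-Q_E)/2},\qquad b\asymp q^{(uy-Q_1)/2}.
\end{equation}

For a prime $\mathfrak P$ of $E$, with ramification index $e_{\mathfrak P}$ and
residue degree $f_{\mathfrak P}$, let $\rho_{\mathfrak P,s}\le k+1$ be the
dimension of $\mathfrak P^{s-1}A_0/\mathfrak P^sA_0$ over $o_E/\mathfrak P$.
Then $Q_E=\sum f_{\mathfrak P}\rho_{\mathfrak P,s}^2$. On the other hand
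$Q_0=\sum_t\rho_t^2$, where $\rho_t$ is the sum of
$f_{\mathfrak P}\rho_{\mathfrak P,s}$ over all $\mathfrak P$ and all
$(t-1)e_{\mathfrak P}<s\le te_{\mathfrak P}$. Since
$\sum e_{\mathfrak P}f_{\mathfrak P}=d$, Cauchy's inequality gives the first of
the bounds
$$Q_0\le dQ_E,\qquad Q_E\le(k+1)(y+2i),$$
and the second is immediate. The module $A_0$ has a filtration whose quotients
are $A_1$ and two modules of length $i$, and $A_1$ is generated by $u$ elements.
So $\len\Hom(A_0,A_1)\le Q_1+2ui$. By Lemma \ref{over},
$$\log_q\ell\le\tfrac18\big(dQ_E+3Q_1+4ui-2(y+i)\big).$$
Together with (\ref{ab}), this shows that $a^{1/2}b\ell\ll q^x$, where
$$x=\frac{(k+1)(y+2i)}4+\frac{(d-2)Q_E}8+\Big(\frac u2-\frac14\Big)(y+i).$$
The first two terms add up to at most $N'(y+2i)/8\le N'(y+i)/4$.
\end{proof}

\begin{lem}\label{small}
If $\p\in S$, then $ab\ell\ll j^{(N-1)/2}$.
\end{lem}

\begin{proof}
Up to bounded index, $P^\vee$ has an orthogonal basis over each field factor of
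$E\times F$. Rescale these vectors so that their norms lie in fixed sets of
representatives of the square classes. There are finitely many local algebras
$E$. So $W\perp U$ with the rescaled vectors has finitely many possible
isomorphism types. For each type, fix an orthogonal $F$-basis in the line
through each rescaled vector. We obtain an orthogonal $F$-basis $e_1,\dots,e_N$
of $V$ with $|(e_t,e_t)|\asymp1$. Since $P\subset P^\vee$ and
$[P^\vee:P]\asymp j^2$, there are $c_t\ge0$ with
$$P^\vee\subset\bigoplus_t\p^{-c_t}e_t\qquad\text{and}\qquad q^{\sum c_t}\asymp j.$$
Let $P_*=\bigoplus_t oe_t$.

Let $L'$ be one of the $\ell$ lattices. It lies in $P^\vee$. Choose a basis of
$L'$ with a fixed Gram matrix $Q'$, and let $g$ be the matrix whose columns are
its coordinates. The entries in row $t$ of $g$ are $O(q^{c_t})$. One has
$g^{-1}=Q'^{-1}\,{}^tg\,Q$, where $Q$ is the diagonal Gram matrix of the $e_t$.
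So $|\det g|\asymp1$, and the entries in column $t$ of $g^{-1}$ are
$O(q^{c_t})$. By Jacobi's identity for complementary minors, a minor of $g$ with
set of rows $I$ is
$$\ll\min\big(q^{\sum_{t\in I}c_t},\,q^{\sum_{t\notin I}c_t}\big)\ll j^{1/2}.$$
Therefore
\begin{equation}\label{near}
[L'+P_*:P_*]\ll j^{1/2}.
\end{equation}
The stabilizer of $P_*$ in $\OO(W)\times\OO(U)$ has measure $\asymp1$, so the
orbit of $P$ under it has $\gg ab$ elements. Each of them is the largest
submodule of $\ell$ lattices. This gives $\gg ab\ell$ distinct lattices which
are isometric to $L$ and satisfy (\ref{near}).

We count all such lattices by the Cartan decomposition of $\OO(V)$. Consider an
element of a maximal split torus with exponents $\pm t_1,\pm t_2,\dots$, where
$t_1\ge t_2\ge\dots\ge0$. Its double coset gives $O(q^{\sum_s(N-2s)t_s})$
lattices, and for these the index in (\ref{near}) is $\asymp q^{\sum t_s}$. The
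total is $O(j^{(N-2)/2+\epsilon})$.
\end{proof}

\begin{prop}\label{irrational}
There is $s<\alpha$ such that $\sum\vol(\Sigma)^{-s}$, taken over all irrational
$\Sigma$, converges. In particular, there are $O(T^s)$ irrational $\Sigma$ of
volume at most $T$.
\end{prop}

\begin{proof}
Fix $d$. Let $D$ be the discriminant of $E$, let $h$ be the order of the
$2$-torsion of its class group, and let $j=\prod_\p j_\p$. Call $\p$ bad if it
lies in $S$, ramifies in $E$, or has $j_\p>1$. Let $\prod'$ be the product over
the bad primes. A bounded factor at each bad prime contributes
$O((jD)^\epsilon)$. At the other primes $L_\p=P_\p$ is unimodular, $\ell_\p=1$
and $\mu(\SO(P_{0,\p}))=1+O(q^{-2})$. We need three estimates.

\smallskip

{\it The volume of one $\Sigma$.} Let $K_W$ be the stabilizer of $L$ in
$\SO(W)(\A_E)$, including the full archimedean factor. By strong approximation,
$\SO(W)(E)K_W$ is a subgroup which contains the kernel of the spinor norm. Its
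spinor norms include the totally positive elements of $E$, the squares, and the
units at all primes which are not over bad primes. So its index is
$O((jD)^\epsilon h)$. Its cosets share the volume (\ref{tam}) equally (compare
Lemma 3.2 in \cite{WX}). As in Proposition \ref{volume}, $\SO(W)(E)\cap K_W$ has
bounded index in the stabilizer of $\Pi$. By Lemma \ref{lower},
\begin{equation}\label{one}
\vol(\Sigma)\gg(jD)^{-\epsilon}h^{-1}D^{r/2}\,{\prod}'\max(a_\p,j_\p^{k/2}).
\end{equation}

\smallskip

{\it The total volume for one genus of $P$.} Fix $P$. The classes of $L$ with
largest submodule $P$ are orbits of $\OO(P_0)\times\OO(P_1)$ on a set of at most
$\prod\ell_\p$ lattices. Since $\OO(P_1)$ has bounded order, $\vol(\Sigma)$ is
comparable to the size of the orbit times $\vol(\OO(P_0)\backslash\Pi)$. By
(\ref{tam}), the sum of the latter volumes over the genus of $P_0$ is
$\ll(jD)^\epsilon D^{r/2}\prod'a_\p$. By Siegel's mass formula, the genus of
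$P_1$ has $\ll(jD)^\epsilon\prod'b_\p$ classes. This is trivial for $u\le1$, and
for $u=2$ it uses $L(1,\chi)\ll(jD)^\epsilon$ for the quadratic character $\chi$
attached to $U$. Hence the sum over all $\Sigma$ with $P$ in a given genus
satisfies
\begin{equation}\label{genus}
\sum\vol(\Sigma)\ll(jD)^\epsilon D^{r/2}\,{\prod}'a_\p b_\p\ell_\p .
\end{equation}

\smallskip

{\it The number of genera.} Fix $E$ and all $j_\p$. By Jordan splitting, there
are $O((1+\log_qj_\p)^{O(1)})$ possible classes of $P_\p$ at a bad prime. At the
other primes the class is determined by the determinants of $W$ and $U$. These
are square classes with even valuation away from the bad primes. The signatures
are fixed. So there are $O((jD)^\epsilon h)$ genera.

\smallskip

Now let $\sigma=(N-\eta)/k$ with $0<\eta\le1/4$, and put
$$w_\p=a_\p b_\p\ell_\p\cdot\max(a_\p,j_\p^{k/2})^{-\sigma}.$$
For $\p\in S$, Lemma \ref{small} gives $w_\p\ll j_\p^{-3/8}$. For $\p\notin S$,
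Lemma \ref{large} and $N'\ge2k+2$ give
$$w_\p\le a_\p^{1/2}b_\p\ell_\p\,j_\p^{-k(\sigma-1/2)/2}
\ll j_\p^{-(N'-k+1)/4+\eta/2}\le j_\p^{-9/8}.$$
Write $\vol(\Sigma)^{1-\sigma}=\vol(\Sigma)\cdot\vol(\Sigma)^{-\sigma}$. Use
(\ref{genus}) for the first factor and (\ref{one}) for the second. Each $j_\p$
is a power of $q$, so the sum over all $(j_\p)$ converges, and
$$\sum_\Sigma\vol(\Sigma)^{1-\sigma}\ll\sum_Eh^{1+\sigma}D^{-(\sigma-1)r/2+\epsilon}.$$

By \cite{Sc2}, there are $O(X^{(d+2)/4})$ extensions $E/F$ of degree $d$ with
$D\le X$. It is enough to show that the terms on the right are $O(D^{-x})$ with
$x>(d+2)/4$ when $\sigma$ is replaced by $N/k\ge d(k+1)/k$, since we can then
take $\eta$ and $\epsilon$ small. If $d=2$, genus theory gives
$h\ll D^\epsilon$, and $(\sigma-1)r/2\ge(k+1)(k+2)/4\ge3$. If $d\ge3$, we use
the class number bound $h\ll D^{1/2+\epsilon}$ and
$$\frac{(\sigma-1)r-(1+\sigma)}2\ge\frac{3d-4}2>\frac{d+2}4 .$$
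The first inequality holds because $r=3$ and $\sigma\ge3d/2$ for $k=2$, while
$r\ge6$ and $\sigma>d$ for $k\ge3$. The proposition follows with $s=\sigma-1$.
\end{proof}

\section{Counting the closed planes via equidistribution}\label{sec.count}

We return to a congruence lattice $\Gamma$ and to the notation of Section
\ref{sec.vol}. Let $\tau_\p$ be the $GL(L_\p)$-invariant probability measure on
$Y(F_\p)$, and let $\tau=\prod_\p\tau_\p$.

We use the following theorem on flag varieties (see \cite{FMT} and \S3, \S6 in
\cite{Pe}). For the height attached to an adelic metric on the Pl\"ucker line
bundle, the number of points of $Y(F)$ of height at most $B$ is asymptotic to a
positive constant times $B^N$, and these points equidistribute in $Y(\A_F)$ for
the Tamagawa measure of the metric. If $w$ spans $\wedge^mU$, the product
formula gives
$$H(U)=\prod_\p\|w\|_\p\cdot\prod_{v\mid\infty}|(w,w)|_v^{1/2},$$
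where $\|\ \|_\p$ is the norm defined by $\wedge^mL_\p$. So $H$ is a standard
height multiplied by a positive continuous function on $Y^+$. It follows that
there is a non-zero Radon measure $\tau_\infty$ on $Y^+$ with
\begin{equation}\label{peyre}
\lim_{B\to\infty}B^{-N}\sum_{H(U)\le B}\varphi(U)=\int\varphi\,d\tau_\infty\,d\tau
\end{equation}
for all $\varphi\in C_c(Y^+\times Y(\Af))$. Up to a constant, $\tau_\infty$ is
the measure attached to the metric $|(w,w)|^{1/2}$, so it is invariant under the
real orthogonal groups. For $\psi\in C_c(\HH^n)$, the function
$\widetilde\psi(U)=\int_{\Pi_U}\psi$ lies in $C_c(Y^+)$. By invariance there is
$\kappa_0>0$, depending only on $V$, $L$ and $k$, such that
\begin{equation}\label{crofton}
\int_{Y^+}\widetilde\psi\,d\tau_\infty=\kappa_0\int_{\HH^n}\psi .
\end{equation}

The function $\Phi$ involves all primes, so (\ref{peyre}) does not apply to it
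directly. For $A\ge2$ and $z\ge1$, define
$$g_z(U)=\prod_{\substack{\p\notin S,\ q>z\\ \rho_\p(U)=1}}\Big(1+\frac Aq\Big)
\prod_{\substack{\p\notin S,\ q>z\\ \rho_\p(U)\ge2}}A .$$
Fix a compact set $\Omega\subset Y^+$, and let
$Y_B=\{U\in Y(F)\cap\Omega: B\le H(U)<2B\}$.

\begin{lem}\label{sieve}
There is $\delta>0$ such that the following hold for $B\ge1$.

1). The set $Y_B$ has $O(B^N)$ elements, and $O(B^{N-\delta})$ of them are
special.

2). $\sum_{U\in Y_B}(g_z(U)-1)\ll_AB^N/z+B^{N-\delta}$.
\end{lem}

\begin{proof}
We count subspaces through reduced bases, as in \cite{Sc1}. Fix a Euclidean norm
on $V\otimes_\Q\R$. For $U\in\Omega$, the lattice $L\cap U$ has covolume
$\asymp H(U)$. Choose $u_1,\dots,u_m\in L\cap U$ successively, each as short as
possible outside the $F$-span of the previous ones. Let
$\lambda_1\le\dots\le\lambda_m$ be the powers of $2$ with
$\lambda_a\le\|u_a\|<2\lambda_a$. The successive minima of $L\cap U$ over $\Z$
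are comparable to the $\lambda_a$, each taken $f$ times. By Minkowski's second
theorem, $\prod\lambda_a^f\asymp B$ and $\bigoplus ou_a$ has bounded index in
$L\cap U$. It also follows that the $u_a$-coordinate of any $x\in U$ is
$O(\|x\|/\lambda_a)$ at all real places.

The box of tuples $(x_a)\in L^m$ with $\|x_a\|\ll\lambda_a$ has $O(B^N)$ points.
By adding $o$-multiples of $u_a$ to $u_b$ for $a<b$, we see that each $U$ of
type $\lambda$ is spanned by
$$\gg w(\lambda)=\prod_{a<b}(\lambda_b/\lambda_a)^f$$
tuples in this box. The sum of $w(\lambda)^{-1}$ over all types is $O(1)$, so
$\sharp Y_B\ll B^N$. Let $\eta>0$ be small. The types with
$\lambda_m/\lambda_1>B^\eta$ contribute $O(B^{N-\eta/2})$ subspaces. All primes
with $\rho_\p(U)\ge1$ divide the integer $H(U)^2$, so $g_z(U)\ll B^\epsilon$. We
may therefore discard these types in both parts. For the remaining ones,
$$RB^{-\eta}\ll\lambda_a\ll RB^\eta,\qquad R=B^{1/(mf)}.$$

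1). Suppose that an element of $\Gamma_{\Pi_U}$ is not scalar on $U$. Since the
image of $\Lambda$ has finite index in $\Gamma$, this element is represented by
a similitude in $\End(L)$ whose multiplier $\nu$ lies in a fixed finite set. It
has bounded norm on $U$, because $U\in\Omega$. So its matrix $X$ in the basis
$(u_a)$ has bounded denominators and entries $O(B^\eta)$. The Gram matrix $Q$ of
the $u_a$ satisfies ${}^tXQX=\nu Q$. As $X$ is not scalar, this does not hold
for all symmetric $Q$, and so it is a non-trivial quadratic condition on the
tuple. There are $B^{O(\eta)}$ choices of $X$, which gives
$O(B^{N+O(\eta)}/R)$ tuples in all.

If $U$ is special and $\Gamma_{\Pi_U}$ acts on $U$ by scalars, then $\Gamma$
contains the involution which is $1$ on $U^\perp$ and $-1$ on $U$. It determines
$U$ and has a fixed point in a compact set depending only on $\Omega$. There are
finitely many such involutions.

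2). Let $\mathfrak d_1$ and $\mathfrak d_2$ be the products of the primes
$\p\notin S$ with $\rho_\p(U)=1$ and $\rho_\p(U)\ge2$ respectively. The Gram
matrix of any $m$-tuple in $L\cap U$ has corank at least $\rho_\p(U)$ modulo
$\p$. In the space of tuples, corank at least $1$ defines a hypersurface, and
corank at least $2$ defines a subvariety of codimension at least $2$. Indeed,
the dependent tuples have codimension $k+2$, and the Gram map is smooth on the
independent ones.

Put $\theta=1/(10mf)$. Let $\mathfrak a$ and $\mathfrak b$ be coprime squarefree
ideals of norm at most $B^\theta$. The sides of our boxes are
$\gg\Nm(\mathfrak{ab})$. Counting tuples by residue classes, dividing by
$w(\lambda)$ and summing over $\lambda$, we get
\begin{equation}\label{level}
\sharp\{U:\mathfrak a\mid\mathfrak d_1,\ \mathfrak b\mid\mathfrak d_2\}
\ll C^{\omega(\mathfrak{ab})}(\Nm\mathfrak a)^{-1}(\Nm\mathfrak b)^{-2}B^N .
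\end{equation}
Here $C$ is a constant and $\omega$ is the number of prime factors.

For large primes we use the geometric sieve (Theorem 3.3 in \cite{Bh}). For two
coprime integral polynomials in $t$ variables, it shows that the number of
$x\in\Z^t$ with $\|x\|\le X$ at which their values have a common prime factor
larger than $Z$ is $O(X^t/Z+X^{t-1+\epsilon})$. Take two coprime polynomials
over $o$ in the ideal of the locus of corank at least $2$. Their norms to $\Q$
are coprime polynomials in the $Nmf$ coordinates over $\Z$. So the number of $U$
for which $\mathfrak d_2$ has a prime factor of norm larger than $B^{\theta/2}$
is $O(B^{N+O(\eta)-\theta/(2f)})$. If $\mathfrak d_2$ has no such factor and
$\Nm\mathfrak d_2>B^\theta$, then it has a divisor $\mathfrak b$ with
$B^{\theta/2}<\Nm\mathfrak b\le B^\theta$. By (\ref{level}) this happens for
$O(B^{N-\theta/2+\epsilon})$ subspaces. For small $\eta$ we may thus assume that
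$\Nm\mathfrak d_2\le B^\theta$.

Now expand
$$g_z(U)=\sum_{\mathfrak a\mid\mathfrak d_1,\ \mathfrak b\mid\mathfrak d_2}
A^{\omega(\mathfrak a)}(\Nm\mathfrak a)^{-1}(A-1)^{\omega(\mathfrak b)},$$
where $\mathfrak a$ and $\mathfrak b$ are composed of primes with $q>z$. The
terms with $\Nm\mathfrak a>B^\theta$ add up to $O(B^{-\theta+\epsilon})$ for
each $U$. By (\ref{level}), the other terms with $\mathfrak{ab}\ne o$ contribute
$$\ll B^N\Big(\prod_{q>z}\big(1+O(q^{-2})\big)-1\Big)\ll B^N/z$$
to the sum over $U$.
\end{proof}

The sets $\{\rho_\p\ge1\}$ and $\{\rho_\p\ge2\}$ have $\tau_\p$-measure
$O(q^{-1})$ and $O(q^{-2})$. By Lemma \ref{beta}, for every fixed $s>0$,
\begin{equation}\label{moment}
\int|\beta_\p^s-1|\,d\tau_\p\ll q^{-2}.
\end{equation}
Hence the formula for $\Phi$ defines a positive function almost everywhere on
$Y(\Af)$, and all its moments are finite. We set
\begin{equation}\label{constant}
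c=\frac{N}{N-k}\,\kappa_0\vol(M)\int_{Y(\Af)}\Phi^{N/k}\,d\tau .
\end{equation}

\begin{thm}\label{weighted}
For every non-negative $\Psi\in C_c(M)$,
$$\lim_{T\to\infty}T^{-\alpha}\sum_{\substack{\Sigma\ \mathrm{rational}\\ \vol(\Sigma)\le T}}
\frac1{\vol(\Sigma)}\int_\Sigma\Psi=\frac c{\vol(M)}\int_M\Psi .$$
\end{thm}

\begin{proof}
Write $\Psi=\sum_{\gamma\in\Gamma}\psi\circ\gamma$ with $\psi\in C_c(\HH^n)$
non-negative, and let $\Omega$ be the support of $\widetilde\psi$. Let $e(U)$ be
the order of the pointwise stabilizer of $\Pi_U$. Unfolding gives
$$\int_{\Sigma_U}\Psi=e(U)\sum_{U'\in\Gamma U}\widetilde\psi(U').$$
So the sum in the theorem is the sum of $e(U)\widetilde\psi(U)/\vol(\Sigma_U)$
over all $U\in Y(F)\cap\Omega$ with $\vol(\Sigma_U)\le T$.

Let $\Phi_z$ be defined in the same way as $\Phi$, using only $S$ and the primes
with $q\le z$, both in the product and in $\Theta(U)$. If $A$ is large, Lemma
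\ref{beta} gives
\begin{equation}\label{trunc}
\Phi^{\pm1}\ll g_1\qquad\text{and}\qquad|\log\Phi-\log\Phi_z|\ll z^{-1}+g_z-1 .
\end{equation}
In particular $\Phi(U)^{\pm1}\ll H(U)^\epsilon$. By Proposition \ref{volume} and
Lemma \ref{sieve}, 1), we may replace $e(U)$ by $1$ and $\vol(\Sigma_U)$ by
$H(U)^k/\Phi(U)$ for all $U$, with an error $o(T^\alpha)$. Put $B=T^{1/k}$, and
consider the measures
$$\nu_B=B^{-N}\sum_U\widetilde\psi(U)\,\delta_{(H(U)/B,\ \Phi(U))}$$
on $(0,\infty)^2$. We have to find the limit of $\int\phi\,d\nu_B$, where
$\phi(t,x)=xt^{-k}$ for $t^k\le x$ and $\phi(t,x)=0$ otherwise.

The function $\Phi_z$ is bounded above and below. It depends on finitely many
primes and is $K$-invariant. At these primes the orbits of non-degenerate
subspaces are open, so $\Phi_z$ is locally constant outside a closed set of
measure zero. Thus (\ref{peyre}) applies to continuous functions of $\Phi_z$. By
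(\ref{trunc}) and Lemma \ref{sieve}, 2), the sum of $|\log\Phi-\log\Phi_z|$ over
$Y_B$ is $O(B^N/z)+o(B^N)$. Also $\Phi_z\to\Phi$ almost everywhere for $\tau$.
Let $B\to\infty$ and then $z\to\infty$. Using (\ref{crofton}), we find that
$\nu_B$ converges against compactly supported continuous functions to
$$\nu=\Big(\kappa_0\int\psi\Big)\,Nt^{N-1}dt\otimes\Phi_*\tau .$$
The curve $t^k=x$ has measure zero for $\nu$.

It remains to control the tails. Any fixed power of $g_1$ is at most the
function $g_1$ formed with a larger $A$. So (\ref{trunc}) and Lemma \ref{sieve}
give, for each fixed $a>0$,
$$\nu_B\big([t,2t)\times[x,2x)\big)\ll t^N\min(x,x^{-1})^a$$
uniformly in $B$. Such a box contributes $O(xt^{N-k}\min(x,x^{-1})^a)$ to
$\int\phi\,d\nu_B$, and it contributes only if $t^k\le2x$. For $a>N/k$ these
bounds are summable over all dyadic $t$ and $x$. Therefore
$$\lim_{B\to\infty}\int\phi\,d\nu_B=\int\phi\,d\nu
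=\frac N{N-k}\,\kappa_0\int\psi\cdot\int\Phi^{N/k}d\tau .$$
Since $\int\psi=\int_M\Psi$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\epsilon>0$. Choose $0\le\Psi\le1$ in $C_c(M)$ which equals $1$ on the
compact set of Lemma \ref{cusp} and has $\int_M\Psi\ge(1-\epsilon)\vol(M)$.
Every term of the sum in Theorem \ref{weighted} then lies between $1-\epsilon$
and $1$. Letting $\epsilon\to0$, we see that the number of rational $\Sigma$ of
volume at most $T$ is asymptotic to $cT^\alpha$. The irrational ones contribute
$o(T^\alpha)$ by Proposition \ref{irrational}.
\end{proof}

Define real numbers $a(\Xi)$, for the subgroups $\Xi$ of $\Theta$, recursively
by $\sum_{\Xi'\subset\Xi}a(\Xi')=(\sharp\Xi)^{N/k}$.

\begin{cor}\label{euler}
With $\tau_S=\prod_{\p\in S}\tau_\p$, one has
$$c=\frac{N\kappa_0C_0^{N/k}\vol(M)}{N-k}\sum_{\Xi\subset\Theta}a(\Xi)
\int_{\Theta_S(U)\supset\Xi}\beta_S^{N/k}d\tau_S
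\prod_{\p\notin S}\int_{\Theta_\p(U)\supset\Xi}\beta_\p^{N/k}d\tau_\p ,$$
and the products converge absolutely.
\end{cor}

\begin{proof}
Substitute $(\sharp\Theta(U))^{N/k}=\sum_{\Xi\subset\Theta(U)}a(\Xi)$ in
(\ref{constant}). The condition $\Xi\subset\Theta(U)$ is local. The factor at
$\p$ is $1+O(q^{-2})$ by Lemma \ref{beta} and (\ref{moment}). The partial
products of the integrands are dominated by a multiple of
$\prod_\p\max(1,\beta_\p^{N/k})$, which is integrable by (\ref{moment}).
\end{proof}

\section{Application to hypersurfaces}\label{sec.app}

We first remove the congruence hypothesis from the order of magnitude.

\begin{proof}[Proof of Theorem \ref{order}]
1). A lattice of simplest type is commensurable with a congruence lattice. The
assertion follows from Theorem \ref{main} and (\ref{comm}).

2). By Theorem 1.1 in \cite{BFMS}, a hyperbolic orbifold of finite volume with
infinitely many maximal totally geodesic suborbifolds of dimension at least $2$
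is arithmetic. Hypersurfaces are maximal. So if $\cN_{n-1}(M,T)$ is unbounded,
then $\Gamma$ is arithmetic. It is well known that an arithmetic lattice with a
closed hyperplane is of simplest type. Indeed, the reflection in the hyperplane
lies in the commensurator (see \S1 in \cite{BBKS}), and only the groups of
simplest type contain reflections (see \cite{Vi}, and Chapter 10 in \cite{MR}
for $n=3$). Now apply 1) with $k=n-1$.
\end{proof}

The case $n=3$ is the bound expected in \cite{MO}.

\begin{cor}
A hyperbolic $3$-manifold $M$ of finite volume contains $O_M(T)$ properly
immersed totally geodesic surfaces of area at most $T$. If it contains
infinitely many such surfaces, this bound has the right order.
\end{cor}

For hypersurfaces one has $m=1$, so $\rho_\p\le1$ and $\Theta_\p(U)=\Theta$ for
all $\p\notin S$. The sum in Corollary \ref{euler} then reduces to a single
Euler product. We compute it for surfaces.

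\begin{exa}
Let $M$ be a congruence arithmetic hyperbolic $3$-orbifold which contains a
totally geodesic surface, for instance any Bianchi orbifold. Then
$\cN_2(M,T)\sim cT$ as $T\to\infty$. For $\p\notin S$, the factor at $\p$ in
Corollary \ref{euler} is
$$\frac{(1-q^{-2})(1-\chi q^{-2})}{1+q^{-2}}\Big(1-\frac1q+\frac1{q+\chi}\Big),$$
where $\chi=1$ if $\det V$ is a square in $F_\p$ and $\chi=-1$ otherwise.
\end{exa}

\begin{proof}
The lattice is of simplest type, as recalled above. For a Bianchi group, $V$ is
the space of binary hermitian matrices over the imaginary quadratic field with
the form $-\det$, and $\Spin(V)$ is the Weil restriction of $SL_2$. So Theorem
\ref{main} applies, with $N/k=2$.

The quaternary space $\overline L$ has $q^3-\chi q$ anisotropic lines and
$q^2+1+(1+\chi)q$ isotropic lines. For an anisotropic line,
$\Spin(\overline W_0)=SL_2$ and $\beta_\p=1-q^{-2}$. For an isotropic line,
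$\Spin(\overline W_0)$ is a torus with $q-\chi$ points and $\beta_\p=1-\chi/q$.
Therefore
$$\int\beta_\p^2\,d\tau_\p=
\frac{(q^3-\chi q)(1-q^{-2})^2+(q^2+1+(1+\chi)q)(1-\chi/q)^2}{q^3+q^2+q+1},$$
which simplifies to the stated expression for both values of $\chi$.
\end{proof}

\end{document}
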